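\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ex}[prop]{Example}
\def\R{\mathbb R}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\Hm}{H_h^{-1/2}}
\newcommand{\step}[1]{\smallskip\noindent$\bullet$ {\bf #1}}

\title[Damped waves on sub-Riemannian surfaces]{Geometric control and sharp decay rates for damped waves on sub-Riemannian surfaces}
\author{Claude}
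\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a geometric control theorem for the damped wave equation associated with an arbitrary smooth H\"ormander sum of squares on a closed surface. Nothing is assumed about the step or the shape of the singular set. In step $k$ the system is stable at rate $t^{-1/(k-1)}$, but the true rate is often faster and is not determined by the step. For real-analytic structures we show that the norm of the semiclassical resolvent is comparable to the number of sub-Riemannian balls of radius $h$ needed to cover the worst undamped analytic arc, provided this arc is interior to the undamped region. The optimal rate is then $t^{-1/(d-1)}$, possibly with an explicit logarithm, where $d>1$ is the box dimension of the arc, a rational number. On generic almost-Riemannian surfaces the optimal rate is $t^{-1}$, although tangency points have step three, and singular curves that carry a tangency point need not be damped.

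The proof uses no normal form reduction. It rests on the monotonicity of the vertical energy flux, measured at the scale of one wavelength, and on counting the cells of phase space allowed by the uncertainty principle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
On a closed Riemannian manifold, damped waves decay exponentially when every geodesic meets the damping region \cite{RT,BLR}. For a subelliptic operator, geodesics can spiral for an arbitrarily long time in a small region \cite{Le}. Two questions follow: which condition replaces geometric control, and which geometric quantity gives the decay rate?

For analytic operators of step $k$ and arbitrary damping, Laurent and L\'eautaud \cite{LL} obtained the rate $(\log t)^{-1/k}$. Polynomial rates are known for model geometries. The Schr\"odinger observability theorems of Burq and Sun \cite{BS} for the Baouendi-Grushin operator, and of Fermanian Kammerer and Letrouit \cite{FL} for quotients of H-type groups, give the rate $t^{-1/2}$ through \cite{AL}. Letrouit and Sun \cite{LS} proved the rate $t^{-1/(2m)}$ for $\partial_x^2+|x|^{2m}\partial_y^2$ damped on a horizontal strip. Arnaiz and Sun \cite{AS}, whose work is our starting point, treated $\partial_x^2+V(x)\partial_y^2$ on the torus, with $V$ having one non-degenerate zero. They introduced an elliptic and a subelliptic control condition and showed that these yield the optimal rate $t^{-1}$. For related work on quantum limits and on the heat equation, see \cite{CHT,AR,Ar,BHT}.

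These polynomial rates are obtained by reduction to a fixed family of oscillators. No such reduction is available at a tangency point of a generic almost-Riemannian surface, or where the singular set has a cusp, a crossing or an isolated point. In this article we give a control condition that applies to every sub-Laplacian in dimension two, and we identify the exact rate for analytic and for generic structures.

\subsection{Setup}
Let $M$ be a closed connected surface with a smooth positive density, and let $X_1,\dots,X_n$ be smooth real vector fields satisfying H\"ormander's condition. The \emph{step} at $z$ is the least $k$ such that the brackets of length at most $k$ span $T_zM$. Set
$$\Delta=-\sum_jX_j^*X_j,\qquad p(z,\zeta)=\sum_j\la\zeta,X_j(z)\ra^2,$$
and let $\cZ$ be the \emph{singular set}, where the $X_j$ do not span the tangent plane. We study
\begin{equation}\label{dwe}
\partial_t^2u-\Delta u+b\,\partial_tu=0,\qquad E[u](t)=\tfrac12\|\partial_tu\|_{L^2}^2+\tfrac12\sum_j\|X_ju\|_{L^2}^2.
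\end{equation}
Throughout, $b\ge0$, $b\not\equiv0$, and $\sqrt b$ is Lipschitz. The last condition holds for every non-negative $b\in C^2(M)$. Let $\mathcal A$ be the generator of \eqref{dwe} on the energy space, in which functions differing by a constant are identified. The quantities of interest are
$$\mathsf D(t)=\sup_{\|(u,\partial_tu)|_{t=0}\|_{D(\mathcal A)}\le1}E[u](t)^{1/2},\qquad
R(h)=\|(-h^2\Delta-1\pm ihb)^{-1}\|_{\mathcal L(L^2)}.$$
The passage from $R$ to $\mathsf D$ is recalled in Appendix \ref{app}.

Near every point there are \emph{normal coordinates} $(x,y)$, meaning that
\begin{equation}\label{normal}
p=\xi^2+W(x,y)\eta^2,\qquad W\ge0
\end{equation}
(see Section \ref{s:boxes}). In these coordinates $\cZ=\{W=0\}$. A point $(x,y)$ has step $m+1$ exactly when $W(\cdot,y)$ vanishes to order $2m$ at $x$.

\begin{definition}
A \emph{box} is an open rectangle $\cB=I\times J$, relatively compact in a normal chart, such that $W>0$ on $\partial I\times\bar J$ and $\partial_x^{2m}W>0$ on $\bar\cB$ for some $m\ge1$. We set
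\begin{equation}\label{defL}
w_h(x,y)=\max_{|s|\le h}W(x+s,y)^{1/2},\qquad \underline w_h(y)=\min_{x\in\bar I}w_h(x,y),\qquad L_\cB(h)=\int_J\frac{dy}{\underline w_h(y)}.
\end{equation}
\end{definition}

Every singular point of step $m+1$ lies in arbitrarily small boxes with this value of $m$.

\subsection{Main results}

\subsubsection{The control condition}
Let $\overline{T^*M}$ be the fiberwise radial compactification of $T^*M$. Let $\Sigma_\infty$ be the set of characteristic directions at fiber infinity. It has two points above each $z\in\cZ$, given in normal coordinates by $\eta=\pm\infty$, $\xi/\eta=0$. The set $\mathcal E=p^{-1}(1)\cup\Sigma_\infty$ is compact.

\begin{definition}\label{d:GCC}
A closed set $\cS\subset\mathcal E$ is \emph{invariant} if
\begin{itemize}
\item[(a)] $\cS\cap p^{-1}(1)$ is invariant under the Hamiltonian flow of $p$;
\item[(b)] in every normal chart, the function $y|_\cS$ has no local maximum and no local minimum (strict or not) at a point of $\cS\cap\Sigma_\infty$.
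\end{itemize}
The damping satisfies \emph{(GCC)} if no non-empty invariant set lies above $\{b=0\}$.
\end{definition}

Along a geodesic, $\dot y=2W\eta$ has the sign of $\eta$. Condition (b) says that a ray which reaches infinity continues in the same vertical direction, either along $\cZ$ or along a geodesic. When $\cZ=\emptyset$, (GCC) is the classical condition.

We call the structure \emph{generic almost-Riemannian} if each point of $\cZ$ is the origin of normal coordinates in which
\begin{equation}\label{generic}
W=e_0\,x^2\quad\text{(Grushin point)}\qquad\text{or}\qquad W=e_0\,(y-x^2\psi(x))^2\quad\text{(tangency point)},
\end{equation}
with $e_0(x,y)>0$ and $\psi(0)\neq0$. By \cite{ABS}, this is the generic situation for structures locally generated by two vector fields.

\begin{prop}\label{p:criteria}
\emph{(GCC)} holds in each of the following cases.
\begin{itemize}
\item[(i)] Each connected component of $\{b=0\}$ lies in a normal chart. This is true if all components are small enough.
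\item[(ii)] The structure is generic almost-Riemannian, and $\{b>0\}$ meets every complete geodesic and every component of $\cZ$ without tangency points.
\item[(iii)] The structure is generic almost-Riemannian, and $\{b=0\}$ lies in a sufficiently thin neighborhood of the components of $\cZ$ that have a tangency point.
\end{itemize}
\end{prop}

\begin{thm}\label{t:upper}
Assume \emph{(GCC)}, and let $\cB_1,\dots,\cB_l$ be boxes covering $\cZ\cap\{b=0\}$. There are $C,h_0>0$ such that, for $0<h\le h_0$,
\begin{equation}\label{main}
R(h)\le\frac Ch\Big(1+\sum_{i=1}^lL_{\cB_i}(h)\Big).
\end{equation}
In particular, if the step on $\{b=0\}$ is at most $k$, with $k\ge2$, then $R(h)\le Ch^{-k}$ and $\mathsf D(t)\le Ct^{-1/(k-1)}$.
\end{thm}

\subsubsection{The exact rate}
Let $\mathcal N(\gamma,h)$ be the least number of Carnot-Carath\'eodory balls of radius $h$ that cover an arc $\gamma$. Suppose that the $X_j$ are real-analytic in a chart around $z$. We show in Section \ref{s:arcs} that every non-constant analytic arc $\gamma:[0,s]\to M$ with $\gamma(0)=z$ satisfies, for $s$ small,
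$$\mathcal N(\gamma,h)\asymp h^{-d}\log^\ell(1/h),\qquad d\in\mathbb Q,\quad\ell\in\{0,1\}.$$
Among these pairs there is a lexicographically largest one, $(d(z),\ell(z))$. It is upper semicontinuous in $z$, and $d(z)$ lies between $1$ and the step.

\begin{thm}\label{t:analytic}
Assume \emph{(GCC)}, and suppose that $\cZ\cap\{b=0\}$ is non-empty and that the $X_j$ are real-analytic near it. Let $(d,\ell)$ be the maximum of $(d(z),\ell(z))$ on this set. Then $R(h)\le Ch^{-d}\log^\ell(1/h)$ for small $h$.

Suppose moreover that the maximum is attained at an interior point of $\{b=0\}$.
\begin{itemize}
\item If $d>1$, then as $h\to0$ and $t\to\infty$,
$$R(h)\asymp h^{-d}\log^\ell(1/h),\qquad \mathsf D(t)\asymp\Big(\frac{\log^\ell t}{t}\Big)^{\frac1{d-1}}.$$
\item If $d=1$, then $\ell=1$, the bound on $R(h)$ is attained up to a constant along a sequence $h\to0$, and $\mathsf D(t)\le Ce^{-c\sqrt t}$.
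\end{itemize}
\end{thm}

\begin{ex}
Let $b$ vanish exactly on a small disc centered at the origin of a normal chart. By Proposition \ref{p:criteria}(i) and formula \eqref{phi} below, we obtain the following rates.
$$\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c}
W&\text{step}&(d,\ell)&\mathsf D(t)\\\hline
x^{2m}&m+1&(m+1,0)&\asymp t^{-1/m}\\
(y-x^2)^2&3&(2,0)&\asymp t^{-1}\\
(x^2-y^3)^2&3&(7/3,0)&\asymp t^{-3/4}\\
x^2(y-x^2)^2&4&(2,1)&\asymp t^{-1}\log t\\
x^2+y^4&2&(3/2,0)&\asymp t^{-2}\\
x^2+y^2&2&(1,1)&\lesssim e^{-c\sqrt t}
\end{array}$$
\end{ex}

\begin{rem}
Heuristically, a wave of wavelength $h$ needs a time of order $h$ to cross a ball of radius $h$. When it is guided along $\gamma$, it therefore stays undamped for a time $h\mathcal N(\gamma,h)$, which is the length of $\gamma$ measured at resolution $h$. Covering numbers of paths near singular points were studied by Jean \cite{Je}.
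\end{rem}

\subsubsection{Generic almost-Riemannian surfaces}
Here analyticity is not needed.

\begin{thm}\label{t:generic}
On a generic almost-Riemannian surface, \emph{(GCC)} implies $R(h)\le Ch^{-2}$ and $\mathsf D(t)\le Ct^{-1}$. If in addition $\cZ$ meets the interior of $\{b=0\}$, then $R(h)\asymp h^{-2}$ and $\mathsf D(t)\asymp t^{-1}$.
\end{thm}

\begin{rem}
With Proposition \ref{p:criteria}(ii), this contains \cite[Theorem 1]{AS}. With Proposition \ref{p:criteria}(iii), it gives the same rate when a whole closed singular curve is undamped, provided that the curve has a tangency point.
\end{rem}

\begin{rem}
For smooth structures that are neither analytic nor generic we prove only the upper bound. We do not treat dampings that violate (GCC), such as the rectangular ones of \cite{AS}, nor the question on higher-dimensional structures raised there.
\end{rem}

\subsection{Propagation of singularities}
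Quasimodes accumulate mass where they move slowly, so their $L^2$ measures see only the slowest part of the motion. We normalize instead in the semiclassical Sobolev space $\Hm$, whose norm measures flux. Fix an auxiliary Riemannian metric $g$, and set $\Lambda_h=(1-h^2\Delta_g)^{1/2}$ and $\|u\|_{H_h^s}=\|\Lambda_h^su\|_{L^2}$.

\begin{thm}\label{t:prop}
Let $u_h\in C^\infty(M)$, $h\to0$, satisfy
$$\|u_h\|_{\Hm}=1,\qquad\|(-h^2\Delta-1\pm ihb)u_h\|_{L^2}\,\|u_h\|_{L^2}=o(h).$$
Then the support of any semiclassical measure of $\Lambda_h^{-1/2}u_h$ on $\overline{T^*M}$ is a non-empty invariant set lying above $\{b=0\}$.
\end{thm}

\subsection{Structure of the article and strategy of proof}
After the preliminaries of Section \ref{s:prelim}, the upper bound is proved in three stages.
\begin{itemize}
\item[(a)] \emph{Horizontal non-concentration} (Section \ref{s:virial}). A quasimode cannot concentrate at the bottom of the potential well $W\eta^2$. Its mass is therefore controlled by its vertical energy.
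\item[(b)] \emph{Macroscopic flux} (Section \ref{s:prop}). The vertical flux has a sign and is conserved. With (a), this gives Theorem \ref{t:prop} and a global estimate in $\Hm$.
\item[(c)] \emph{Microscopic flux} (Section \ref{s:cells}). We bound uniformly the mass of each cell $\{|\eta|\sim N,\ |y-y'|\le1/N\}$. The multiplier is a bounded increasing function of the generator of dilations about $y'$. This device comes from scattering theory, see for instance Soffer \cite{So}. The uncertainty principle leaves only $O(L_\cB(h))$ cells, and Theorem \ref{t:upper} follows.
\end{itemize}
In Section \ref{s:quasi} we compute $L_\cB$ from Puiseux expansions and construct matching quasimodes.

\section{Notations and preliminaries}\label{s:prelim}

\subsection{Global notations}
We write $\|\cdot\|$ for the $L^2$ norm, $D=-i\partial$ and $\la s\ra=(1+|s|^2)^{1/2}$. Inner products are linear in the first argument. The constants in $\lesssim$ and $\asymp$ are independent of $h$, which is always small. We use the classes $\Psi_h^s$ and the microsupport in $\overline{T^*M}$ as in \cite[Appendix E]{DZ}. In a chart we also use the tangential norms $\|w\|_s=\|\la hD_y\ra^sw\|$. Since $\la\eta\ra\le\la(\xi,\eta)\ra\le\la\xi\ra\la\eta\ra$,
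\begin{equation}\label{tang}
\|w\|_{\Hm}^2\lesssim\|w\|_{-1/2}^2\lesssim\|w\|_{\Hm}\big(\|w\|_{\Hm}+\|hD_xw\|_{\Hm}\big).
\end{equation}

\subsection{Normal coordinates and boxes}\label{s:boxes}
At each point some $X_j$ is non-zero, so the equation $p(z,dx)=1$ can be solved locally by the method of characteristics. Take for $y$ a first integral of $\sum(X_jx)X_j$ with $dy\ne0$. These coordinates can be chosen analytic if the $X_j$ are. Then $X_j=c_j\partial_x+f_j\partial_y$ with $\sum c_j^2=1$ and $\sum c_jf_j=0$, which is \eqref{normal} with
$$W=\sum_jf_j^2.$$
The fields $\partial_x$ and $f_j\partial_y$ generate the same module as the $X_j$. Their brackets of length $l\ge2$ have the form $f\partial_y$, with $f$ in the ideal generated by the $\partial_x^if_j$, $i<l$. This gives the description of the step stated after \eqref{normal}. Note also that $W^{1/2}$, $w_h$ and $\underline w_h$ are Lipschitz, uniformly in $h$.

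Write the density as $\rho^2dxdy$. A real symmetric second order operator is determined by its principal symbol up to a potential, so
\begin{equation}\label{Ph}
P_h:=\rho(-h^2\Delta)\rho^{-1}=(hD_x)^2+\sum_jY_j^*Y_j+h^2V,\qquad Y_j=f_j\,hD_y,
\end{equation}
with $V$ smooth and real. We write $Yv=(Y_jv)_j$.

When working in a box $I\times J$, we extend the coefficients to $I\times\R$ by replacing $y$ with a smooth function of $y$. This function is chosen equal to $y$ near $\bar J$, with values close to $\bar J$, and with compactly supported derivative. Test functions on $I\times\R$ are smooth, compactly supported in $x\in I$, and Schwartz in $y$.

\begin{lemma}\label{l:poly}
In a box, the following hold uniformly in $y$. Every sublevel set of $W(\cdot,y)$ in $I$ has at most $2m$ components. For intervals $I'\subset I''$ in a fixed neighborhood of $\bar I$,
\begin{equation}\label{poly}
|I'|^{2m}+|I'|\sup_{I'}|\partial_xW|\lesssim\sup_{I'}W,\qquad \sup_{I''}W\lesssim\Big(\frac{|I''|}{|I'|}\Big)^{2m}\sup_{I'}W.
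\end{equation}
In particular $1\lesssim L_\cB(h)\lesssim h^{-m}$. Finally, for $\epsilon>0$ and $w\in H^1(I)$,
\begin{equation}\label{uncert}
\|w\|_{L^2(I)}^2\le\epsilon\|hD_xw\|_{L^2(I)}^2+C_\epsilon\,\underline w_h(y)^{-2}\|W(\cdot,y)^{1/2}w\|_{L^2(I)}^2.
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from Rolle's theorem. A finite difference of order $2m$ gives $|I'|^{2m}\lesssim\sup_{I'}W$. Hence the Taylor polynomial of degree $2m-1$ at a point of $I'$ is $O(\sup_{I'}W)$ on $I'$. The rest of \eqref{poly} follows from Taylor's formula and the equivalence of norms on polynomials.

For \eqref{uncert}, cut $I$ into intervals of length comparable to $\epsilon'h$. By \eqref{poly}, each of them contains a subinterval of fixed relative length on which $W\gtrsim\epsilon'^{\,2m}\underline w_h^2$. Apply Poincar\'e's inequality on each interval and take $\epsilon'$ small.
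\end{proof}

\subsection{A priori estimates}
For $B\in\Psi_h^s$, the sum-of-squares structure gives
\begin{equation}\label{comm}
[h^2\Delta,B]=h\sum_jB_j\,hX_j+h^2B_0,
\end{equation}
with $B_0,B_j\in\Psi_h^s$ microsupported in the microsupport of $B$. We also have
\begin{equation}\label{RS}
\sum_{i,j}\|hX_i\,hX_jw\|_{\Hm}+\sum_j\|hX_jw\|_{\Hm}\lesssim\|(h^2\Delta+1)w\|_{\Hm}+\|w\|_{\Hm}.
\end{equation}
Indeed, the same inequality in $L^2$ follows from (A1) of Appendix \ref{app} and an integration by parts. Apply it to $\Lambda_h^{-1/2}w$ and absorb the commutators, which carry a factor $h$.

It is enough to prove \eqref{main} on smooth functions, since they form a core and the operator is Fredholm of index zero. For $u\in C^\infty(M)$ set
\begin{equation}\label{delta}
r=(-h^2\Delta-1\pm ihb)u,\qquad\delta^2=h^{-1}\|r\|\|u\|+h^{-2}\|r\|^2,\qquad\delta_1=\delta+\|u\|_{\Hm}.
\end{equation}
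Taking the imaginary part of $\la r,u\ra$ gives
\begin{equation}\label{apriori}
\|\sqrt b\,u\|\le\delta,\qquad\|(h^2\Delta+1)u\|\lesssim h\delta.
\end{equation}
Thus the left side of \eqref{RS} with $w=u$ is $O(\delta_1)$.

\begin{lemma}\label{l:cutoff}
Let $\cB$ be a box, let $\chi\in C_c^\infty(\cB)$ satisfy $\partial_x\chi=0$ near $\cZ$, and set $v=\chi\rho u$. Then
$$\|v\|_{-1/2}+\|Yv\|_{-1/2}+h^{-1}\|[P_h,\chi]\rho u\|_{1/2}+h^{-1}\|(P_h-1)v\|\lesssim\delta_1.$$
\end{lemma}

\begin{proof}
The first two terms are bounded by \eqref{tang} and \eqref{RS}. Next,
$$[P_h,\chi]=-2ih\Big(\chi_x\,hD_x+\sum_jf_j\chi_yY_j\Big)-h^2\big(\chi_{xx}+\partial_y(W\chi_y)\big).$$
Since $\chi_x$ is supported in $\{W>0\}$, all coefficients here lie in the ideal generated by the $f_j$. For $w$ supported in $\cB$,
$$\|f_jw\|_{1/2}\lesssim\|f_jw\|_{H_h^{1/2}}\lesssim\|w\|_{\Hm}+\|hD_xw\|_{\Hm}+\|Yw\|_{\Hm}.$$
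So \eqref{RS} bounds the third term. The fourth then follows from \eqref{apriori}.
\end{proof}

\section{Non-concentration in the horizontal variable}\label{s:virial}

Fix a box $I\times J$. The following virial inequality is uniform over all shapes of the wells.

\begin{lemma}\label{l:virial}
Let $N\ge1$ and $q=N^2W$. For a test function $w$ set $F=(P_h-h^2V-1)w$. For all small $\epsilon>0$,
$$\|w\|^2\le C\epsilon\|N^{-1}hD_yw\|^2+C_\epsilon\mathcal R^2,\qquad \mathcal R=\|q^{1/2}w\|+\|Yw\|+h^{-1}\|(1+q)^{-1/2}F\|,$$
with constants independent of $N$.
\end{lemma}

\begin{proof}
Pairing $F$ with $w$ gives $\|hD_xw\|\lesssim\|w\|+\mathcal R$.

\step{Step 1: The multiplier.}
Fix $y'$. For small $\epsilon$, the set $\{x:q(x,y')<\epsilon\}$ is a union of at most $2m$ intervals $I_i\Subset I$, and $q(\cdot,y')=\epsilon$ at their endpoints. By \eqref{poly} there is a small $c_0>0$, independent of $\epsilon$, such that $q(\cdot,y')\ge\epsilon/2$ at the points of $I_i$ within $3c_0|I_i|$ of an endpoint. Let $e$ be the indicator function of the union of those $I_i$ with $|I_i|<\epsilon h$.

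On each of the other intervals choose $a,a_1\in C_c^\infty(I_i)$ by rescaling fixed functions, so that:
\begin{itemize}
\item $a=0$ within $c_0|I_i|$ of the endpoints, and $a'=1$ at distance at least $2c_0|I_i|$ from them;
\item $a_1\ge0$ is supported within $3c_0|I_i|$ of the endpoints, and $a'+a_1\ge0$;
\item $|a|+|a'|+a_1+|I_i|^2|a_1''|\le C$.
\end{itemize}
Set $a=a_1=0$ elsewhere. If $|y-y'|\le c\sqrt\epsilon/N$, then $|q^{1/2}(x,y)-q^{1/2}(x,y')|\le\sqrt\epsilon/4$. For such $y$ we have $q\le2\epsilon$ on the $I_i$, and, using \eqref{poly} again,
\begin{equation}\label{mult}
\begin{gathered}
\partial_xa+a_1\ge0,\qquad 1\le\partial_xa+e+C_\epsilon q,\qquad a_1+h^2|\partial_x^2a_1|\le C_\epsilon q,\\
|\partial_x(aq)|\le C\epsilon,\qquad\int e\,dx\le2m\epsilon h.
\end{gathered}
\end{equation}
Now average $a,a_1,e$ with a partition of unity in $y$ at scale $c\sqrt\epsilon/N$. We obtain bounded functions of $(x,y)$ that satisfy \eqref{mult} everywhere. Moreover $|\partial_ya|\le C_\epsilon N$, and $q\le2\epsilon$ on the supports of $a$ and $a_1$.

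\step{Step 2: The identity.}
Integration by parts gives
\begin{align*}
\Re\la F,2a\partial_xw+a_1w\ra=\iint&(\partial_xa+a_1)|h\partial_xw|^2+\big(\partial_xa-a_1-\tfrac{h^2}2\partial_x^2a_1\big)|w|^2\\
&+\big(a_1W-\partial_x(aW)\big)|h\partial_yw|^2\\
&+\Re\Big(W\,h\partial_yw\;\overline{(2\partial_ya\,h\partial_xw+h\partial_ya_1\,w)}\Big)\,dxdy.
\end{align*}
We have $W^{1/2}(|\partial_ya|+|\partial_ya_1|)\le C_\epsilon$. So the left side and the last term are both bounded by $C_\epsilon\mathcal R(\|w\|+\mathcal R)$. By \eqref{mult},
$$\iint\partial_xa\,|w|^2\le C\epsilon\|N^{-1}hD_yw\|^2+C_\epsilon\mathcal R(\|w\|+\mathcal R).$$
The one-dimensional Sobolev inequality gives $\iint e|w|^2\le C\epsilon\|w\|\|hD_xw\|$. Insert both bounds in the second inequality of \eqref{mult}, multiplied by $|w|^2$ and integrated. Young's inequality concludes the proof.
\end{proof}

Let $1=\sum_N\Pi_N$, $N=1,2,4,\dots$, be a Littlewood-Paley decomposition in $hD_y$. Here $\Pi_1$ is supported in $|\eta|\le2$, and $\Pi_N=\psi(hD_y/N)$ is supported in $N/2\le|\eta|\le2N$ for $N\ge2$. Write $v_N=\Pi_Nv$ and
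\begin{equation}\label{cellnorm}
|w|_N=\sup_{y'\in\R}\|w\|_{L^2(I\times[y',y'+1/N])},\qquad[v]=\sup_N|v_N|_N.
\end{equation}
Thus $[v]^2$ is the largest mass carried by a single cell.

\begin{prop}\label{p:virial}
For every test function $v$,
\begin{align}
\|v\|_{-1/2}&\lesssim\|Yv\|_{-1/2}+\|v_1\|+h^{-1}\|(P_h-1)v\|_{-1/2},\label{V1}\\
[v]&\lesssim[Yv]+\|v\|_{-1/2}+\|Yv\|_{-1/2}+h^{-1}\|(P_h-1)v\|.\label{V2}
\end{align}
\end{prop}

\begin{proof}
Let $N\ge2$. We write $B_N$ for any $h$-pseudodifferential operator in $y$, with parameter $x$, whose symbol is bounded in $S^0$ and supported in $N/2\le|\eta|\le2N$, up to a remainder $O((h/N)^\infty\la\eta\ra^{-\infty})$. The symbolic calculus gives
\begin{equation}\label{dyadic}
Nf_j\Pi_N=B_NY_j+hB_N,\qquad[Y_j,\Pi_N]=hB_N,\qquad[P_h,\Pi_N]=h\sum_jB_NY_j+h^2B_N.
\end{equation}
Let $|\cdot|_*$ be either $\|\cdot\|$ or $|\cdot|_N$. The kernel of $B_N$ is $O\big(\frac Nh\la\frac Nh(y-y_1)\ra^{-2}\big)$, and both norms are translation invariant. Hence
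$$|B_Nw|_*\lesssim\{w\}_N:=\sum_{N/4\le N'\le4N}|\Pi_{N'}w|_*+\frac hN\|w\|_{-1/2}.$$

Apply Lemma \ref{l:virial} to $w=\theta v_N$. In the first case take $\theta=1$. In the second take $\theta=\theta_0(N(y-y'))$, with $\theta_0\in C_c^\infty$ equal to $1$ on $[0,1]$. We have $\|N^{-1}hD_yw\|\lesssim|v_N|_*$. Since $|\partial_yW|\lesssim W^{1/2}$,
$$(1+q)^{-1/2}\big|[P_h,\theta]v_N\big|\lesssim\big(h|Yv_N|+h^2(1+q^{1/2})|v_N|\big)\mathbf 1_{\supp\theta}.$$
With \eqref{dyadic}, this bounds $\mathcal R$. Taking the supremum over $y'$ and then $\epsilon$ small, we get
$$|v_N|_*\lesssim\{Yv\}_N+h\{v\}_N+h^{-1}\|\Pi_N(P_h-1)v\|.$$
For \eqref{V1}, square, divide by $N$ and sum. For \eqref{V2}, take the supremum over $N$. In both cases the terms with a factor $h$ are absorbed.
\end{proof}

\section{Propagation of semiclassical measures}\label{s:prop}

\subsection{Proof of Theorem \ref{t:prop}}
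Pass to a subsequence defining the measure. It is a probability measure, and we call its support $\cS$. Since $\|u_h\|\gtrsim1$, the hypothesis gives $\delta\to0$ in \eqref{delta}. We drop the index $h$.

\step{Step 1: Standard properties.}
By \eqref{apriori}, $\cS$ lies above $\{b=0\}$. The operator $h^2\Delta+1$ is elliptic off $\mathcal E$, so $\cS\subset\mathcal E$. Since $(h^2\Delta+1)u=o_{L^2}(h)$, the usual commutator argument with compactly supported symbols shows that $\cS\cap p^{-1}(1)$ is flow invariant. For $B\in\Psi_h^0$ we also have:
\begin{itemize}
\item[(F1)] If $B$ is microsupported off $\cS$, then $Bu\to0$ and $B\,hX_ju\to0$ in $\Hm$. This follows from \eqref{comm} and \eqref{RS} applied to $Bu$.
\item[(F2)] If $B$ is microsupported off $\cS\cup\Sigma_\infty$, then $Bu\to0$ in $H_h^2$. This follows from (F1) and from ellipticity at fiber infinity.
\end{itemize}

\step{Step 2: A gap in frequency.}
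Suppose that $y|_\cS$ has a local extremum at a point $\zeta_0\in\cS\cap\Sigma_\infty$ above the origin of a normal chart. Changing $y$ into $-y$ and $u$ into $\bar u$ if necessary, we may assume that it is a maximum and that $\eta=+\infty$ at $\zeta_0$.

Choose a small box $\cB=I\times J$ around the origin. Choose $\chi_1\in C_c^\infty(I)$, equal to $1$ near $0$, with $W>0$ on $\supp\chi_1'\times\bar J$. For $R_0\ge2$ large we have $R_0^2W>1$ on this last set, and
$$\cS\cap\{(x,y)\in\bar\cB,\ \eta\ge R_0\}\subset\{y\le0\}.$$
Along a trajectory in $p^{-1}(1)$ with $\eta>0$, the function $y$ is strictly increasing. Indeed $\dot y=2W\eta$, we have $|\dot x|=2$ where $W=0$, and the zeros of $W(\cdot,y)$ are isolated. By flow invariance, $\cS$ has no point with $x\in I$, $y=0$ and $R_0<\eta<\infty$. As $\cS$ is closed, we can shrink $J$ so that $\cS$ misses
$$\{x\in\supp\chi_1,\ y\in\bar J,\ 2R_0\le\eta\le3R_0\}.$$

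Let $\sigma(\eta)$ be smooth, equal to $0$ for $\eta\le2R_0$ and to $1$ for $\eta\ge3R_0$. Let $\chi_0\in C_c^\infty(-1,1)$ equal $1$ on $[-\frac12,\frac12]$. Above $\cB$, the symbol
$$e=\chi_1(x)\sigma(\eta)\chi_0(\xi/\eta)\in S^0$$
is locally constant near $\cS\cup\Sigma_\infty$, and it equals $1$ near $\zeta_0$.

\step{Step 3: The flux vanishes.}
We now write $u$ for $\rho u$, and quantize symbols by operators whose kernels are compactly supported in $\cB\times\cB$. Choose real functions $\phi,\theta,\theta_1\in C_c^\infty(J)$ with
$$\phi'=\theta^2-\theta_1^2,\qquad\theta(0)\ne0,\qquad\supp\theta_1\subset\{y>0\}.$$
Let $A$ be a self-adjoint quantization of $\phi e^2$. By (A2) of Appendix \ref{app}, $\|[\sqrt b,A]u\|\lesssim\|u\|_{H^{-1}}\lesssim1$. The equation and \eqref{apriori} therefore give
$$|\Im\la P_hu,Au\ra|\lesssim\|r\|\|u\|+h\|\sqrt b\,u\|\|\sqrt b\,Au\|=o(h).$$
On the other hand,
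$$\Im\la P_hu,Au\ra=\Im\la hD_xu,[hD_x,A]u\ra+\sum_j\Im\la Y_ju,[Y_j,A]u\ra+O(h^3).$$
Modulo $h\Psi_h^{-1}$ and operators in $\Psi_h^0$ microsupported off $\cS\cup\Sigma_\infty$, we have
$$\tfrac ih[hD_x,A]\equiv0,\qquad\tfrac ih[Y_j,A]\equiv\Op(\phi'e^2f_j)\equiv\Op(\phi'e^2/\eta)\,Y_j.$$
The functions $u$, $hD_xu$ and $Y_ju$ are locally bounded in $\Hm$. By (F2) we obtain
$$\|\Op(\theta e\eta^{-1/2})Yu\|^2=\|\Op(\theta_1e\eta^{-1/2})Yu\|^2+o(1).$$
The right side tends to $0$ by (F1).

Take $\theta_2\in C_c^\infty(\{\theta\ne0\})$ with $\theta_2(0)\ne0$. At each point of $\supp(\theta_2e)$, either $\theta e\neq0$ or the point is not in $\cS$. Consequently,
\begin{equation}\label{fluxzero}
B'Yu\to0\ \text{ in }\Hm\quad\text{for every }B'\in\Psi_h^0\text{ microsupported in }\supp(\theta_2e).
\end{equation}

\step{Step 4: The mass vanishes.}
Let $B=\Op(\theta_2e)$ and $v=Bu$. As in \eqref{comm},
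$$h^{-1}[P_h,B]=B'\,hD_x+\sum_jB_jY_j+hB_0,$$
where $B'=2[D_x,B]$ is microsupported off $\cS$. By (F1) and \eqref{fluxzero}, both $Yv$ and $h^{-1}[P_h,B]u$ tend to $0$ in $\Hm$. Their images under $hD_x$ are bounded in $\Hm$ by \eqref{RS}. So by \eqref{tang} they tend to $0$ for $\|\cdot\|_{-1/2}$.

We also have $\|B(P_h-1)u\|=o(h)$ and $\|\Pi_1v\|=O(h^\infty)$. Then \eqref{V1} gives $\|v\|_{-1/2}\to0$. Since $B$ is elliptic at $\zeta_0$, this contradicts $\zeta_0\in\cS$. \qed

\begin{cor}\label{c:global}
Under \emph{(GCC)}, $\|u\|_{\Hm}\lesssim\delta$ for all $u\in C^\infty(M)$ and all small $h$.
\end{cor}

\begin{proof}
A sequence violating this bound, once normalized, satisfies the hypotheses of Theorem \ref{t:prop}.
\end{proof}

\subsection{Proof of Proposition \ref{p:criteria}}
Let $\cS$ be an invariant set above $\{b=0\}$. The function $y$ is strictly monotone on trajectories with $\eta\ne0$. So a local extremum of $y|_\cS$ can occur only at a finite point with $\eta=0$. The trajectory through such a point is a horizontal line.

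(i) Each component of the compact set $\{b=0\}$ has a relatively open and closed neighborhood contained in a normal chart. If $\cS$ had a point above this neighborhood, we could maximize $y$ there. The resulting horizontal line would leave the neighborhood, which is impossible.

(ii) Here $\cS\subset\Sigma_\infty$, and $\Sigma_\infty$ is a union of circles. By Definition \ref{d:GCC}(b), $\cS$ contains no point above a tangency point and no endpoint of an arc of $\Sigma_\infty\setminus\cS$. Hence it projects onto a union of components of $\cZ$ without tangency points, and so it is empty.

(iii) Suppose that the projection of $\cS$ misses the vertical sides of a box and one section $I\times\{y_1\}$, $y_1\in J$. Then it misses the whole box, as one sees by minimizing $|y-y_1|$. Cover the components in question by finitely many small boxes of the forms \eqref{generic}. If $\{b=0\}$ is thin enough, it lies in their union and misses their vertical sides. It also misses a section of each tangency box, so these boxes are free of $\cS$. If a Grushin box shares a point of $\cZ$ with a free box, then its section through that point meets $\{b=0\}$ only inside the free box, again by thinness. It is therefore free as well. We conclude by connectedness. \qed

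\section{Mass of the cells and the upper bound}\label{s:cells}

Fix a box $\cB=I\times J$ and an interval $J_0\Subset J$. In this section $v\in C_c^\infty(I\times J_0)$.

\subsection{Counting cells}

\begin{lemma}\label{l:count}
We have $\|v\|^2\lesssim L_\cB(h)\,[v]^2+\|(P_h-1)v\|^2$.
\end{lemma}

\begin{proof}
Let $\mathcal M=\|v\|^2+\|(P_h-1)v\|^2$. Integration by parts gives $\|hD_xv\|^2+\|Yv\|^2\lesssim\mathcal M$. Then \eqref{dyadic} gives $\sum_{N\ge2}\|NW^{1/2}v_N\|^2\lesssim\mathcal M$.

Set $E_N=\{y\in J:N\underline w_h(y)\le R_1\}$. By \eqref{uncert},
$$\sum_{N\ge2}\|v_N\|_{L^2(I\times(J\setminus E_N))}^2\le C(\epsilon+C_\epsilon R_1^{-2})\mathcal M.$$
The decay of the kernel of $\Pi_N$ gives $\sum_N\|v_N\|^2_{L^2(y\notin J)}\lesssim h^2\|v\|^2$. Choosing $\epsilon$ small and then $R_1$ large, we find
$$\|v\|^2\lesssim[v]^2+\sum_{N\ge2}\|v_N\|^2_{L^2(I\times E_N)}+\|(P_h-1)v\|^2.$$
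Since $\underline w_h$ is Lipschitz, the $1/N$-neighborhood of $E_N$ in $J$ lies in $E_N^+=\{y\in J:N\underline w_h\le R_1+C\}$. So $E_N$ is covered by $O(N|E_N^+|)$ intervals of length $1/N$. Finally $\sum_NN\mathbf 1_{E_N^+}\lesssim1/\underline w_h$, whence $\sum_NN|E_N^+|\lesssim L_\cB(h)$.
\end{proof}

\subsection{The flux through a horizontal line}
Fix $y'\in J$ and translate so that $y'=0$. All constants are uniform in $y'$. Let
$$G=yD_y-\tfrac i2,\qquad U_tw(y)=e^{itG}w(y)=e^{t/2}w(e^ty),\qquad D_yU_t=e^tU_tD_y.$$
With $K=20$, define
$$k(s)=\int_0^s\frac{d\sigma}{(\sigma^2+K^2)^2}=\mathrm{p.v.}\int\frac{\kappa(t)}{it}e^{its}dt,\qquad\kappa(t)=\frac{(1+K|t|)e^{-K|t|}}{4K^3},$$
and set $A=k(G)$. This operator is bounded, self-adjoint and commutes with $D_x$. It satisfies $D_yA=k(G-i)D_y$. By interpolation and duality, it is therefore bounded for $\|\cdot\|_{\pm1/2}$, uniformly in $h$.

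For a function $\Phi(t,x,y)$ write $S[\Phi]=\int\Phi(t,x,y)U_t\,dt$. Then
\begin{equation}\label{Srules}
\|S[\Phi]\|\le\int\sup_{x,y}|\Phi|\,dt,\qquad S[\Phi]G=S[i\partial_t\Phi],\qquad[G,S[\Phi]]=S[yD_y\Phi].
\end{equation}

\begin{lemma}\label{l:flux}
We have
\begin{align}
\|\la G\ra^{-2}Yv\|^2&\lesssim|\Im\la P_hv,Av\ra|+h^2\|\la G\ra^{-1}v\|^2,\label{flux}\\
|\Re\la bv,Av\ra|&\lesssim\|\sqrt b\,v\|^2+\|v\|_{-1/2}^2.\label{damp}
\end{align}
\end{lemma}

\begin{proof}
We omit the variable $x$. We have $Y_jA=k(G-i)Y_j+hT_j$, where
$$T_j=[f_j,k(G-i)]D_y=S[\kappa F_j]\,(G+\tfrac i2)$$
and
$$F_j(t,y)=\frac{f_j(y)-f_j(e^ty)}{ity}=i\int_0^1e^{st}(\partial_yf_j)(e^{st}y)\,ds.$$
Since $\partial_yf_j$ has compact support in $y$, all derivatives of $F_j$ under $\partial_t$ and $y\partial_y$ are $O(e^{|t|})$. The derivatives of $\kappa$ up to order four are $O(\la t\ra e^{-K|t|})$, apart from a Dirac mass at $0$ in the fourth. By \eqref{Srules}, $G^\alpha S[\kappa F_j]G^{\alpha'}$ is bounded for integers $\alpha,\alpha'\ge0$ with $\alpha+\alpha'\le4$. Hence
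$$\|\la G\ra^2T_jv\|\lesssim\|\la G\ra^{-1}v\|.$$
The same argument shows that $\la G\ra^2[V,A]\la G\ra^2$ is bounded.

Next, $|k'(s-i\theta)/k'(s)-1|\le\frac12$ for $0\le\theta\le1$. Therefore
$$-\Im k(s-i)=\Re\int_0^1k'(s-i\theta)\,d\theta\gtrsim\la s\ra^{-4}.$$
As $\la(hD_x)^2v,Av\ra$ is real, we deduce that
$$\Im\la P_hv,Av\ra\ge c\|\la G\ra^{-2}Yv\|^2-Ch\|\la G\ra^{-2}Yv\|\|\la G\ra^{-1}v\|-Ch^2\|\la G\ra^{-2}v\|^2.$$
This proves \eqref{flux}.

Let $\beta$ be a compactly supported Lipschitz function equal to $\sqrt b$ on $\cB$. Then
$$\Re\la bv,Av\ra=\la A\beta v,\beta v\ra+\tfrac12\la Tv,v\ra,$$
where
$$T=[\beta,[\beta,A]]=S[\Phi],\qquad\Phi=\kappa(t)\frac{(\beta(y)-\beta(e^ty))^2}{it}.$$
From $|\partial_t\beta(e^ty)|\lesssim\min(1,e^t|y|)$ we get $|\Phi|+|\partial_t\Phi|\lesssim e^{-2|t|}\min(1,|y|)$. So $T$ and $TD_y=S[e^{-t}\Phi/y](G+\frac i2)$ are bounded. Since $T$ is self-adjoint, interpolation gives
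$$|\la Tv,v\ra|\lesssim\|\la D_y\ra^{-1/2}v\|^2\le\|v\|_{-1/2}^2.\qedhere$$
\end{proof}

We next compare these weighted norms with \eqref{cellnorm}. We write $G_{y'}$ when the center matters.

\begin{lemma}\label{l:compare}
We have
\begin{align}
[Yv]&\lesssim h^{-1/2}\sup_{y'\in J}\|\la G_{y'}\ra^{-2}Yv\|+\|Yv\|_{-1/2},\label{trace}\\
\|\la G_{y'}\ra^{-1}v\|&\lesssim\log(1/h)\,[v]+\|v\|_{-1/2}+\|(P_h-1)v\|.\label{hardy}
\end{align}
\end{lemma}

\begin{proof}
The value $\Pi_Nw(x,y')$ equals $(N/h)^{1/2}\la w(x,\cdot),U_t\varphi\ra$, where $e^t=N/h$ and $\varphi$ is one of two fixed Schwartz functions. Since $U_t$ commutes with $G$,
$$\|\Pi_Nw(\cdot,y')\|_{L^2(I)}\lesssim(N/h)^{1/2}\|\la G_{y'}\ra^{-2}w\|.$$
Apply this with $w=Yv$ when $y'\in J$. When $y'\notin J$, the left side is $O(\|Yv\|_{-1/2})$ by the decay of the kernel. Squaring and integrating over an interval of length $1/N$ gives \eqref{trace}.

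For \eqref{hardy}, take $y'=0$. The operator $\mathcal H=(iG+\frac12)^{-1}$ is Hardy's operator, $\mathcal Hw=y^{-1}\int_0^yw$. For $N\ge2$, Hardy's inequality bounds $\mathcal Hv_N$ in $L^2(|y|\le1/N)$ by $C[v]$. Moreover, $v_N$ has a primitive in $y$ obtained by convolving $v_N$ with a kernel that is $O(\la Ny/h\ra^{-2})$. By the Cauchy-Schwarz inequality, this primitive is $O((h/N)^{1/2}[v])$ in $L^\infty_yL^2_x$. So $\mathcal Hv_N$ is $O(h^{1/2}[v])$ in $L^2(|y|\ge1/N)$. Thus $\|\mathcal Hv_N\|\lesssim[v]$.

We use this bound for $2\le N\le h^{-K_1}$, and $\|v_1\|\lesssim\|v\|_{-1/2}$ for $N=1$. For the remaining $N$, the subelliptic estimate (A1) gives
$$\sum_{N>h^{-K_1}}\|v_N\|\lesssim h^{K_1\epsilon_0-1}\big(\|v\|+\|(P_h-1)v\|\big).$$
By Lemma \ref{l:count} and $L_\cB\lesssim h^{-m}$, this is $O([v]+\|(P_h-1)v\|)$ when $K_1$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{t:upper}}
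Let $u\in C^\infty(M)$. By Corollary \ref{c:global}, $\delta_1\lesssim\delta$. In one of the boxes let $v=\chi\rho u$, with $\chi$ as in Lemma \ref{l:cutoff}. Then
$$(P_h-1\pm ihb)v=\chi\rho r+[P_h,\chi]\rho u.$$
Pair this equation with $Av$. By Lemma \ref{l:cutoff}, \eqref{apriori} and \eqref{damp},
$$|\Im\la P_hv,Av\ra|\lesssim\|r\|\|u\|+\|[P_h,\chi]\rho u\|_{1/2}\|v\|_{-1/2}+h|\Re\la bv,Av\ra|\lesssim h\delta^2,$$
uniformly in $y'$. Combining \eqref{V2}, \eqref{trace}, \eqref{flux} and \eqref{hardy}, we get
$$[v]\lesssim\delta+[Yv]\lesssim\delta+h^{1/2}\log(1/h)\,[v].$$
Hence $[v]\lesssim\delta$, and Lemma \ref{l:count} gives $\|v\|^2\lesssim L_\cB(h)\delta^2$.

Since $\cZ$ misses the vertical sides of the boxes, we can choose product cutoffs $\chi$ whose sets $\{\chi=1\}$ cover a neighborhood of $\cZ\cap\{b=0\}$. The rest of $M$ is covered by a compact subset of $\{b>0\}$ and a compact subset of $M\setminus\cZ$. On these two sets the $L^2$ norm of $u$ is $O(\delta)$, by \eqref{apriori} and by \eqref{RS} respectively. With $L=1+\sum L_{\cB_i}$ we have shown
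$$\|u\|^2\lesssim L\big(h^{-1}\|r\|\|u\|+h^{-2}\|r\|^2\big).$$
Therefore $\|u\|\lesssim h^{-1}L\|r\|$, which is \eqref{main}. The last assertion follows from Lemma \ref{l:poly} and Appendix \ref{app}. \qed

\section{Construction of quasimodes along arcs}\label{s:quasi}

\subsection{Covering numbers of analytic arcs}\label{s:arcs}
In normal coordinates, a horizontal curve has speed at most one when $\dot x^2+\dot y^2/W\le1$. We first check the two-dimensional case of the ball-box estimate \cite{NSW}. For $z=(x,y)$ in a box,
$$B(z,h)\subset\{|x'-x|\le h,\ |y'-y|\le2hw_h(z)\}\subset B(z,7h).$$
The first inclusion follows from Gronwall's lemma, since $W^{1/2}$ is Lipschitz. For the second, move horizontally to a point realizing $w_h(z)$, then vertically, then horizontally. By \eqref{poly}, $w_h\asymp w_h(z)$ on this rectangle, and $w_{7h}\asymp w_h$.

It follows that an analytic arc $\gamma$ in $\cB$ satisfies
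\begin{equation}\label{cover}
h\mathcal N(\gamma,h)\lesssim1+\int_\gamma\frac{|dy|}{w_h}\lesssim L_\cB(h).
\end{equation}
For the first inequality, cut $\gamma$ at its successive exits from such rectangles. For the second, use that $y$ is piecewise monotone on $\gamma$. Conversely, if $\gamma$ is a graph over $y$, each ball of radius $h$ contributes $O(h)$ to the integral. In that case $h\mathcal N(\gamma,h)\asymp\int_\gamma|dy|/w_h$.

Now let $W$ be analytic near $z=(0,0)\in\cZ$. By the Weierstrass and Puiseux theorems, for small $y>0$,
$$W=e_0(x,y)\prod_{j=1}^{2m}(x-x_j(y)),\qquad w_h\asymp\prod_{j=1}^{2m}\big(|x-x_j(y)|+h\big)^{1/2},$$
where $e_0>0$ is analytic and the $x_j$ are convergent Puiseux series. The same holds for $y<0$.

A germ of analytic arc at $z$ may lie in $\{y=0\}$, and then $\mathcal N\asymp h^{-1}$. Otherwise it is a graph $x=\tau(y)$ over one side, say $y>0$, with $\tau$ a real Puiseux series. Then $|x_j-\tau|\asymp y^{\theta_j}$ with $\theta_j\in\mathbb Q_{>0}\cup\{\infty\}$. Set
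\begin{equation}\label{phi}
\varphi(s)=\frac12\sum_{j=1}^{2m}\min(s\theta_j,1)-s\quad(s\ge0),\qquad d=1+\max\varphi,
\end{equation}
where the minimum is read as $1$ if $\theta_j=\infty$. The function $\varphi$ is concave and piecewise linear, and $d\in\mathbb Q\cap[1,m+1]$. Put $\ell=1$ if the maximum is attained on a non-trivial interval, and $\ell=0$ otherwise. The substitution $y=h^s$ gives
$$h\mathcal N(\gamma,h)\asymp\int_0^{y_0}\prod_j(y^{\theta_j}+h)^{-1/2}dy\asymp h^{1-d}\log^\ell(1/h).$$

Given a real $x$, choose $i$ minimizing $|x-\Re x_i|$. Then $|\Re x_i-x_j|\le2|x-x_j|$ for all $j$. In a small box around $z$ we therefore have $\underline w_h(y)\asymp\min_iw_h(\Re x_i(y),y)$. So $L_\cB$ is comparable to the largest of the quantities $h\mathcal N(\gamma,h)$ for the finitely many arcs $x=\Re x_i(y)$, $\pm y>0$. With \eqref{cover}, this shows that $(d(z),\ell(z))$ is well defined and upper semicontinuous, and that
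\begin{equation}\label{Ld}
L_\cB(h)\asymp h^{1-d(z)}\log^{\ell(z)}(1/h).
\end{equation}

Suppose finally that $d(z)=1$. Since $w_h(0,y)\lesssim|y|+h$, we have $\ell(z)=1$. Also $z$ is isolated in $\cZ$, because a real root $x_j$ has even multiplicity and gives $\varphi(0)\ge1$.

\subsection{Quasimodes in the polynomial case}

\begin{prop}\label{p:quasi}
Let $z\in\cZ$. Assume either that the structure is analytic near $z$ and $(d,\ell)=(d(z),\ell(z))$ with $d>1$, or that $z$ is a Grushin point and $(d,\ell)=(2,0)$. For every neighborhood $U$ of $z$ and all small $h$, there is a non-zero $u\in C_c^\infty(U)$ with
$$\|(h^2\Delta+1)u\|\lesssim h^d\log^{-\ell}(1/h)\,\|u\|.$$
\end{prop}

\begin{proof}
At a Grushin point we take $\tau=x_1=x_2=0$ below. Only the smoothness of $e_0$ is used.

\step{Step 1: Rescaling.}
Take an arc $x=\tau(y)$, $y>0$, realizing $(d,\ell)$.
\begin{itemize}
\item If $\ell=0$, let $s_0$ be the maximum point of $\varphi$, and let $J_h=[ch^{s_0},2ch^{s_0}]$ with $c$ small.
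\item If $\ell=1$, let $s_0<s_1$ be interior to the interval of maxima, and let $J_h=[h^{s_1},h^{s_0}]$.
\end{itemize}
Call the root $x_j$ \emph{near} if $\theta_j=\infty$ or $s_0\theta_j\ge1$, and \emph{far} otherwise. There is $\epsilon>0$ such that, on $J_h$, near roots satisfy $y^{\theta_j}\lesssim h$ and far roots satisfy $y^{\theta_j}\gtrsim h^{1-2\epsilon}$. The number $n_0$ of near roots is positive. Otherwise $\varphi$ would vanish at $0$ and be linear up to a point beyond $s_0$, which forces $d=1$.

Set
$$\omega(y)=h^{n_0/2}\prod_{\rm far}y^{\theta_j/2},\qquad L=\int_{J_h}\frac{dy}\omega,\qquad\hbar=\frac hL.$$
If $\ell=1$, then $\omega$ is proportional to $y$. In both cases $\omega/y\asymp h^{d-1}$ on $J_h$, and so
$$\hbar\asymp h^d\log^{-\ell}(1/h).$$
We use the variables $X=(x-\tau(y))/h$ and $t\in[0,1]$, where $dt=dy/(L\omega)$. For $|X|\le2h^{-\epsilon}$,
$$W=\omega^2Q,\qquad Q(X,t)=e_1(X,t)\prod_{\rm near}\Big(X-\frac{x_j-\tau}h\Big),\qquad e_1\asymp1.$$

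The function $e_1$ and the coefficients of this polynomial have all their derivatives in $(X,t)$ bounded uniformly in $h$. To see this, note that they depend on $y$ smoothly through three kinds of bounded monomials: a fractional power of $y$, the far quantities $hXy^{-\theta_j}$, and the near quantities $y^{\theta_j}/h$. If $\ell=0$, then $t$ is a fixed smooth function of $y/h^{s_0}$. If $\ell=1$, then $\partial_t=(s_1-s_0)\log(1/h)\,y\partial_y$, but all these monomials are bounded by a positive power of $h$. We extend $e_1$ and $V$ to $X\in\R$ by truncating their argument $X$ smoothly.

Let $\nu(t)=\omega\tau'$, so that $\omega\,hD_y=\mathcal D:=\hbar D_t-\nu D_X$. We claim that $\nu=O(h)$. Indeed,
$$\omega^{-1}\partial_yW=2\omega'Q+L^{-1}\partial_tQ-h^{-1}\nu\,\partial_XQ.$$
For bounded $X$ the left side is bounded, because $|\partial_yW|\lesssim W^{1/2}$. The first two terms on the right are bounded too. Since $n_0>0$, there is a bounded $X$ with $|\partial_XQ|\gtrsim1$, and the claim follows. As $\nu$ is a constant multiple of a fixed Puiseux series, $|(y\partial_y)^i\nu|\lesssim|\nu|$. Thus $\nu$ and $h^2V$ are $O(h^{1/2})$ with all their derivatives in $(X,t)$.

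The measure $dxdy$ is proportional to $\omega\,dXdt$. Put $a=\frac\hbar2\partial_t\log\omega$, so that $|a|+|\partial_ta|\lesssim\hbar\log(1/h)$. Then
\begin{equation}\label{rescaled}
\begin{split}
\omega^{1/2}P_h\omega^{-1/2}&=D_X^2+(\mathcal D-ia)Q(\mathcal D+ia)+h^2V\\
&=D_X^2+\mathcal DQ\mathcal D+h^2V+i[\mathcal D,aQ]+a^2Q.
\end{split}
\end{equation}
The last two terms are multiplications by functions of size $O(\hbar\la X\ra^{n_0})$.

\step{Step 2: The transverse profile.}
For real $\sigma$ let
$$H(t,\sigma)=D_X^2+(\sigma-\nu D_X)Q(\sigma-\nu D_X)+h^2V,\qquad H_0(t,\sigma)=D_X^2+\sigma^2Q.$$
The lowest eigenvalue of $H_0$ is simple, and it increases strictly from $0$ to $\infty$ for $\sigma\in(0,\infty)$. Let $\sigma_0(t)$ be the value at which it equals $1$, and let $\phi_0$ be the normalized positive ground state.

The potentials $Q$ form a locally precompact family with uniform polynomial growth. Hence $\sigma_0\asymp1$, $\la Q\phi_0,\phi_0\ra\asymp1$, and the spectral gap is bounded below. It follows that $\sigma_0$ is bounded in $C^\infty([0,1])$, that $\phi_0$ is bounded in $\mathscr F=C^\infty([0,1];\mathscr S(\R))$, and that the reduced resolvent is uniformly bounded on $\mathscr F$.

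For each integer $i\ge1$ we construct $(\sigma,\phi)=(\sigma_0,\phi_0)+O(h^{1/2})$, with $\sigma$ real, such that
\begin{equation}\label{profile}
F:=(H(t,\sigma(t))-1)\phi=O_{\mathscr F}(h^{i/2}).
\end{equation}
For $i=1$ take $(\sigma_0,\phi_0)$. Suppose that \eqref{profile} holds. Since $H$ is symmetric, $\la F,\phi\ra$ is real, so $\Im\la F,\phi_0\ra=O(h^{(i+1)/2})$. Set
$$\tilde\sigma=-\frac{\Re\la F,\phi_0\ra}{2\sigma_0\la Q\phi_0,\phi_0\ra}.$$
Let $\tilde\phi\perp\phi_0$ solve $(H_0(t,\sigma_0)-1)\tilde\phi=-F-2\sigma_0\tilde\sigma Q\phi_0$ modulo multiples of $\phi_0$. Then $(\sigma+\tilde\sigma,\phi+\tilde\phi)$ satisfies \eqref{profile} with $i+1$ in place of $i$. We stop when $h^{i/2}\le\hbar$.

\step{Step 3: The quasimode.}
Let $0\ne\chi\in C_c^\infty(0,1)$, and let $\chi_0\in C_c^\infty(-1,1)$ equal $1$ near $0$. Define
$$\rho u=\omega^{-1/2}\chi(t)\,\chi_0(h^\epsilon X)\,\phi(X,t)\exp\Big(\frac i\hbar\int_0^t\sigma\Big).$$
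Conjugation by the exponential turns $\mathcal D$ into $\sigma-\nu D_X+\hbar D_t$. The cutoff in $X$ produces an error $O(h^\infty)$. So \eqref{rescaled} and \eqref{profile} give $\|(P_h-1)\rho u\|\lesssim\hbar\|\rho u\|$. The support of $u$ lies in $U$ when $c$ and $h$ are small.
\end{proof}

\subsection{The logarithmic case}

\begin{prop}\label{p:log}
If an isolated point $z$ of $\cZ$ is interior to $\{b=0\}$, then
$$\limsup_{h\to0}\frac{hR(h)}{\log(1/h)}>0.$$
\end{prop}

\begin{proof}
This is an Ehrenfest time argument. By adding vector fields supported away from $z$, we obtain a sub-Laplacian $\Delta'=-\sum X_j^*X_j$ that is elliptic off $z$ and equal to $\Delta$ near $z$. Let $\psi$ be a cutoff equal to $1$ near $z$ and supported where $\Delta'=\Delta$ and $b=0$.

For $\lambda$ large, solve $\partial_t^2u=\Delta'u$ with $u(0)=0$ and with $\partial_tu(0)$ the $L^2$-normalized multiple of $\chi_0(\lambda x)\chi_0'(\lambda^2y)$. On the support of this function $W\lesssim\lambda^{-2}$. Hence the vector $\mathbf u=(\partial_tu,X_ju,u)$ satisfies $\|\partial_t\mathbf u(0)\|\lesssim\lambda$ and $\|\mathbf u(0)\|_{H^{-1}}\lesssim\lambda^{-2}$.

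The energy estimate in $H^{-1}$, which follows from \eqref{comm} with $h=1$, gives $\|\mathbf u(t)\|_{H^{-1}}\lesssim e^{C|t|}\lambda^{-2}$. Conservation of energy for $\partial_tu$ and ellipticity show that $\mathbf u=O(\lambda)$ in $H^1_{\rm loc}(M\setminus\{z\})$ for $|t|\le\lambda$. By interpolation, $\mathbf u=O(\lambda^{-1/4})$ in $L^2_{\rm loc}(M\setminus\{z\})$ for $|t|\le T:=c\log\lambda$.

Thus $\mathbf v=\chi_0(t/T)(\psi u,\psi\partial_tu)$ satisfies
$$\|(\partial_t-\mathcal A)\mathbf v\|\lesssim T^{-1}\|\mathbf v\|,\qquad\|\partial_t\mathbf v\|\lesssim\lambda\|\mathbf v\|,$$
in the norm of $L^2(\R_t)$ with values in the energy space. By Plancherel's theorem, $\|(\mathcal A-is)^{-1}\|\gtrsim\log\lambda$ for some $|s|\le C\lambda$. We conclude by (A3).
\end{proof}

\subsection{Proof of Theorems \ref{t:analytic} and \ref{t:generic}}
For Theorem \ref{t:analytic}, cover $\cZ\cap\{b=0\}$ by finitely many boxes satisfying \eqref{Ld}, and apply Theorem \ref{t:upper}. The lower bounds are Propositions \ref{p:quasi} and \ref{p:log}.

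For Theorem \ref{t:generic}, we have $\underline w_h\asymp h$ in a Grushin box. In a small tangency box,
$$w_h\asymp|y-x^2\psi(x)|+h|x|+h^2\gtrsim h|y|^{1/2}.$$
The last inequality is clear if $|x|\ge c|y|^{1/2}$, and otherwise $w_h\gtrsim|y|+h^2$. So $L_\cB\lesssim h^{-1}$ in both cases, and Theorem \ref{t:upper} applies. Grushin points are dense in $\cZ$, so Proposition \ref{p:quasi} gives the lower bound.

All statements about $\mathsf D(t)$ now follow from (A3) and (A4). \qed

\appendix
\section{Results used as black boxes}\label{app}

\noindent(A1) \emph{Subelliptic estimates} \cite{Ho,RS}. For H\"ormander vector fields there is $\epsilon_0>0$ such that, for smooth $w$ supported in a fixed compact set,
$$\|w\|_{H^{\epsilon_0}}\lesssim\sum_j\|X_jw\|+\|w\|,\qquad\|X_iX_jw\|\lesssim\|\Delta w\|+\|w\|.$$

\smallskip\noindent(A2) \emph{Lipschitz commutators} \cite{CM}. If $\beta$ is bounded and Lipschitz and $T$ has symbol in $S^1_{1,0}$, then $[\beta,T]$ is bounded on $L^2$. Applying this to $T=A\partial_j$ shows that $[\beta,A]:H^{-1}\to L^2$ is bounded, uniformly for symbols of $A$ in a bounded subset of $S^0_{1,0}$. This covers bounded families in $\Psi_h^0$.

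\smallskip\noindent(A3) \emph{The generator.} By Watanabe's theorem \cite{Wa}, an eigenfunction of a smooth sub-Laplacian on a connected surface cannot vanish on a non-empty open set. Hence $\mathcal A$, which has compact resolvent, has no spectrum on $i\R$. Moreover, for small $h$,
$$hR(h)\lesssim\|(\mathcal A\pm ih^{-1})^{-1}\|\lesssim1+hR(h);$$
see \cite[Section 4]{AL} or \cite[Appendix D]{AS}.

\smallskip\noindent(A4) \emph{From resolvent to decay} \cite{BD,BT,RSS}. Let $\mathsf M(s)=\sup_{|\lambda|\le s}\|(\mathcal A-i\lambda)^{-1}\|$, and let $\alpha>0$ and $\ell\ge0$. If $\mathsf M(s)\lesssim s^\alpha\log^\ell s$, then $\mathsf D(t)\lesssim(t^{-1}\log^\ell t)^{1/\alpha}$. The same implication holds with $\asymp$ in both places. If $\mathsf M(s)\lesssim\log s$, then $\mathsf D(t)\lesssim e^{-c\sqrt t}$ for some $c>0$.

\end{document}
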